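\documentclass[11pt]{article}
\usepackage{fullpage,times,amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\wh}{\widehat}

\begin{document}
\title{\Large The Second-Order Term for Maximum Matching\\ in the Edge Arrival Model}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The greedy algorithm finds a $1/2$-approximate matching in one pass over an adversarially ordered stream of edges. Kapralov [SODA'21] showed that no semi-streaming algorithm beats $\frac1{1+\ln 2}$ by a constant, and Assadi, Jiang and Xiang [2026] recently showed that none beats $1/2$ by a constant. This leaves open whether the advantage over greedy can decay arbitrarily slowly with the number of vertices $n$, or must be polynomially small.

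We show that neither is the case: the optimal single-pass semi-streaming ratio is $\frac12+(\log n)^{-\Theta(1)}$. First, we prove that a $(\frac12+\eta)$-approximation in bipartite graphs requires $n^{1+\widetilde\Omega(\eta^4)/\log\log n}$ bits of space, for all $\eta$ down to roughly $\log^{-1/4}n$. Second, we give a deterministic polynomial time algorithm that stores $O(n\sqrt{\log n})$ edges and finds a $(\frac12+\Omega(\frac1{\log n}))$-approximate matching in any graph.
\end{abstract}

\section{Introduction}

In the edge arrival model the edges of a simple $n$-vertex graph $G$ are presented once, in adversarial order. At the end an algorithm must output a matching of $G$. The matching is $\gamma$-approximate if it has at least $\gamma\cdot\nu(G)$ edges, where $\nu(G)$ is the maximum matching size. A \emph{semi-streaming} algorithm~\cite{FKMSZ} uses $n\log^{O(1)}n$ bits of memory, which is enough to maintain a maximal matching and hence to achieve $\gamma=\frac12$.

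A sequence of lower bounds ruled out improving by a constant on $2/3$~\cite{GKK}, on $1-1/e$~\cite{Kap13}, and on $\frac1{1+\ln2}\approx0.59$~\cite{Kap21}. In each case doing so requires $n^{1+\Omega(1/\log\log n)}$ bits. Assadi, Jiang and Xiang lowered the threshold for semi-streaming algorithms to $0.558$~\cite{AJX1} and then to $1/2$~\cite{AJX2}, so greedy has the optimal leading constant. Their reduction starts from a constant size object, called a blueprint, and applies to $\gamma=\frac12+\eta$ with $\eta$ fixed. It states no rate at which the achievable advantage $\eta$ tends to zero. Our main result is a lower bound whose exponent depends polynomially on $\eta$.

\begin{theorem}\label{thm:lower}
There is an absolute constant $C$ such that the following holds for all sufficiently large $n$ and all $\eta$ with $C(\log\log n)^{5/4}/\log^{1/4}n\le\eta\le\frac12$. A single-pass algorithm that, on every $n$-vertex bipartite graph, outputs a $(\frac12+\eta)$-approximate matching with probability at least $1/2$ needs
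$$
n^{1+\Omega\left(\frac{\eta^4}{\log^3(1/\eta)\,\log\log n}\right)}
$$
bits of space. The constant in $\Omega(\cdot)$ is absolute.
\end{theorem}

For constant $\eta$ this gives the space bound of~\cite{Kap21} at the ratio of~\cite{AJX2}. At the other end of the range, it shows that every semi-streaming algorithm has ratio at most $\frac12+O((\log\log n)^{5/4}/\log^{1/4}n)$.

One might expect that the advantage can be pushed much lower, say to $n^{-\Omega(1)}$. Our second result shows that it cannot.

\begin{theorem}\label{thm:alg}
There is a deterministic polynomial time single-pass algorithm that uses $O(n\log^{3/2}n)$ bits and outputs a $(\frac12+\Omega(\frac1{\log n}))$-approximate matching in every $n$-vertex graph, bipartite or not.
\end{theorem}

To our knowledge, no semi-streaming algorithm was previously known to beat $1/2$ by an inverse polylogarithmic amount. Combining Theorem~\ref{thm:alg} with Theorem~\ref{thm:lower} for $\eta=\log^{-\beta/5}n$, we get

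\begin{corollary}
Fix $\beta\in(0,1)$, and let $C'$ be a large enough absolute constant. For every space budget between $C'n\log^{3/2}n$ and $n\cdot\exp(\log^{1-\beta}n)$ bits, the optimal single-pass approximation ratio is $\frac12+(\log n)^{-\Theta_\beta(1)}$. This holds both for bipartite graphs and for general graphs.
\end{corollary}

We do not determine the power of $\log n$ exactly: for semi-streaming algorithms it lies between $1/4$ and $1$. We also do not settle whether a constant advantage requires $n^{1+\Omega(1)}$ space.

\subsection{Related Work}
The lower bounds above all rest on the Ruzsa-Szemer\'edi graphs of Fischer et al.~\cite{FLNRRS}, which are built from nearly orthogonal vectors. The closest work to ours is~\cite{AJX2}, whose ideas we discuss in Section~\ref{sec:overview}. That paper also proves that $1/2$ is optimal for online matching with preemption; the case without preemption is due to~\cite{GKMSW}.

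On the algorithmic side, a $(1-o(1))$-approximation is possible in slightly subquadratic space~\cite{ABKL}. In random order streams, semi-streaming algorithms can approach $2/3$~\cite{Ber} and even exceed it~\cite{AB}. The latter paper also gives a lower bound for a subconstant error, ruling out a $(1-\Theta(1/\log n))$-approximation. For multi-pass lower bounds see~\cite{LNNS} and the references there.

\section{Technical overview}\label{sec:overview}

\paragraph{Random walks and records.} We take the following idea from~\cite{AJX2}. Every vertex performs an unbiased random walk between two absorbing barriers $\pm B$, and the vertices absorbed at $+B$ form a vertex cover of most edges. When a vertex reaches a new maximum $b>0$, it is joined to vertices that have just reached a new maximum near $-b$. Along an ordinary edge the two walks are mirror images from then on, so one endpoint enters the cover. Along a few \emph{special} edges, which the algorithm cannot recognize on arrival, both endpoints may avoid the cover. Nearly every vertex that crosses the midpoint can be matched, while only about half of them enter the cover.

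\paragraph{Our construction: rotating the future.} We implement such walks directly on a torus. As in~\cite{FLNRRS,GKK,Kap21}, edges go along nearly orthogonal directions, one of which is secretly special. As in~\cite{AJX1}, the rounds are combined by a product. The usual next step is to cut the space into slabs and discard the vertices near slab boundaries, a loss that is paid again in every round. We avoid slabs. Each vertex accumulates a \emph{phase}, and its step is the cosine of that phase. An ordinary edge rotates the entire future by almost half a turn, and a special edge rotates it by a full turn. Near orthogonality then costs only a small offset between the two levels, and this cost does not add up over rounds.

We also need enough vertices at low records at all times. We create them on demand, and show that the supply can decay geometrically. This keeps the number of rounds at $\widetilde O(\eta^{-2})$. Each round needs $\widetilde O(\eta^{-2})\log t$ dimensions to host $t$ directions, which explains the power $\eta^4$.

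\paragraph{The algorithm.} Storing an edge whenever the degrees of its endpoints sum to less than $K$ gives ratio about $1/2$. This rule is familiar from edge degree constrained subgraphs~\cite{BS,Ber}. We observe that its analysis has slack whenever $\sum_v d(v)(K-d(v))$ is large, so we treat $d(v)(K-d(v))$ as \emph{mass} held by $v$. Edges with degree sum at most $K-2$ create mass. Edges with sum $K-1$ or $K$ essentially only pass it from one endpoint to the other, and these are the problematic ones.

We label mass by its origin. Roughly, a problematic edge is stored only if its endpoints hold very different mixtures of labels, and the mixtures are then partly exchanged. Few such edges are stored, because each one increases entropy; this use of entropy follows the analysis of the cut-matching game in~\cite{KKOV}. Conversely, suppose that a discarded problematic edge would have been useful. Then much mass must have crossed stored edges that the optimal dual solution covers more than once, and such edges are again slack in the analysis.

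\paragraph{Organization.} Section~\ref{sec:construction} builds the hard instance and Section~\ref{sec:lower} proves Theorem~\ref{thm:lower}. Section~\ref{sec:alg} describes the algorithm and Section~\ref{sec:analysis} proves Theorem~\ref{thm:alg}. The two halves are independent and use separate notation.

\section{The hard instance}\label{sec:construction}

\subsection{Notation and parameter setting}
We write $[a]=\{0,\ldots,a-1\}$. The construction depends on integers $k$ and $t\ge3$, where $k$ is larger than an absolute constant. We set
\begin{description}
\item[(p1)] $L=108k^2$, $\rho=1-1/L$ and $R=\lceil20L\ln k\rceil$, so that $R\le k^3$ and $\rho^R\le k^{-20}$;
\item[(p2)] $B=kR$;
\item[(p3)] $\Lambda=\sqrt{80R\ln k}$, $\delta=1/(\pi\Lambda)$ and $D=\lceil4\delta^{-2}\ln t\rceil$.
\end{description}
The parameter $R$ is both the number of rounds and the largest step of a walk.

\begin{claim}
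There are vectors $a_j\in\{\pm1\}^D$, $j\in[t]$, each with first coordinate $1$, such that $|\langle a_j,a_{j'}\rangle|\le\delta D$ for $j\ne j'$.
\end{claim}
\begin{proof}
Choose the vectors uniformly at random. By Hoeffding's inequality a given pair fails with probability at most $2e^{-\delta^2D/2}\le2/t^2$, so with positive probability no pair fails. Now negate the vectors whose first coordinate is $-1$.
\end{proof}

\subsection{The underlying walk}
For $\theta\in\Z_{2D}$ let $g(\theta)$ be $R\cos(\pi\theta/D)$ rounded toward zero. Then $g(\theta+D)=-g(\theta)$. Let $\xi=g(\theta)$ for a uniform $\theta$. This is a symmetric integer random variable with $|\xi|\le R$ and $\E[\xi^2]\ge(R/\sqrt2-1)^2\ge R^2/4$. Let $S_u$ be the sum of $u$ independent copies of $\xi$.

\begin{lemma}\label{lm:walk}
{\bf (1)} If $T$ is the first time at which $S_T\notin(-2B,0]$, then $\E[\rho^{-T}\mathbf 1_{S_T>0}]\le1$.

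{\bf (2)} For every $a\in(-B,B)$, the probability that $a+S_0,\ldots,a+S_u$ all lie in $(-B,B)$ is at most $2\rho^u$.
\end{lemma}
\begin{proof}
Let $\omega=1/(3B)$ and $\varphi=\E[\cos(\omega\xi)]$. Since $\cos z\le1-z^2/3$ for $|z|\le1$, we have $0<\varphi\le1-\omega^2R^2/12=\rho$. By symmetry of $\xi$, the process $\varphi^{-u}\cos(\omega(S_u+c))$ is a martingale for every $c$.

For {\bf (1)} take $c=-R$ and stop at $T$. The argument of the cosine stays in $[-1,0]$, where the cosine is positive and increasing. Optional stopping for nonnegative martingales gives $\cos(\omega R)\ge\E[\varphi^{-T}\mathbf 1_{S_T>0}]\cos(\omega R)$.

For {\bf (2)} take $c=a$ and stop on leaving $(-B,B)$. The argument stays in $[-1,1]$, so the cosine is at least $1/2$. Hence the probability in question is at most $2\varphi^u$.
\end{proof}

\begin{definition}[Types and records]
A \emph{type} consists of a birth time $\tau_0\in[R]$ and an integer birth level $a\in(-B,0)$. Its walk has position $p_\tau=a+S_{\tau-\tau_0}$ at times $\tau_0\le\tau\le R$. The walk is \emph{absorbed} at the first time that $|p_\tau|\ge B$, although positions remain defined afterwards. It has a \emph{record} at time $\tau\ge\tau_0$ if it has not been absorbed by time $\tau$ and $p_\tau>p_r$ for all $\tau_0\le r<\tau$. In particular, birth is a record.
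\end{definition}

For a multiset $\mathcal T$ of types, let $F(\tau,a)$ be the sum over $\mathcal T$ of the probability of a record at time $\tau$ and level $a$. Let $N_0=c\cdot(2DL)^R$, where the positive integer $c$ will be used to adjust the number of vertices.

\begin{lemma}[Supply of low records]\label{lm:supply}
There is a multiset $\mathcal T$ such that for all $\tau\in[R]$ and all integers $a\in(-B,B)$ one has
$$
F(\tau,a)\le N_0\rho^\tau,\quad\text{with equality if }a<0.
$$
At most $BN_0\rho^\tau$ of its types are born at time $\tau$, and $|\mathcal T|$ is proportional to $c$.
\end{lemma}
\begin{proof}
We choose the types by induction on their birth time $\tau$. Let $I(\tau,a)$ be the contribution to $F(\tau,a)$ of types born before $\tau$. Split it according to the time $\tau-u$ and level $a'<a$ of the preceding record. Between the two records, the displacement from $a'$ stays in $(-2B,0]$. By the Markov property, the inductive hypothesis and Lemma~\ref{lm:walk}, {\bf (1)},
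$$
I(\tau,a)\le\sum_{u=1}^{\tau}\ \sum_{-B<a'<a}F(\tau-u,a')\Pr[T=u,\ S_T=a-a']\le N_0\rho^\tau\,\E[\rho^{-T}\mathbf 1_{S_T>0}]\le N_0\rho^\tau.
$$
If $a<0$, then $I(\tau,a)$ is an integer. Indeed, each $F(\tau-u,a')$ involved equals $N_0\rho^{\tau-u}$, which is a multiple of $(2D)^R$, and the exact transition probabilities are multiples of $(2D)^{-u}$. For each $a<0$ we add $N_0\rho^\tau-I(\tau,a)$ types born at time $\tau$ and level $a$.
\end{proof}

\subsection{Vertex set}
Let $X=\Z_{2D}^D$ and $V=\mathcal T\times X^R$, where repeated types count as distinct. Let $N=N_0|X|^R$. By Lemma~\ref{lm:supply},
\begin{equation}\label{eq:V}
|V|\le BLN.
\end{equation}
The instance is parameterized by \emph{special indices} $J=(J_0,\ldots,J_{R-1})\in[t]^R$. For a vertex $v$ with coordinates $x_0,\ldots,x_{R-1}\in X$ define the phases
$$
\Theta_{-1}(v)=0,\qquad\Theta_\tau(v)=\sum_{r\le\tau}\langle a_{J_r},x_r\rangle\pmod{2D}.
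$$
The vertex starts at the time and level given by its type, and moves by $p_{\tau+1}(v)=p_\tau(v)+g(\Theta_\tau(v))$.

The first coordinate of each $a_j$ is $1$. So for every fixed $J$ and uniformly random $x\in X^R$, the phases $\Theta_0,\ldots,\Theta_{R-1}$ are independent and uniform. Thus a random vertex of a given type performs exactly the walk of that type.

\begin{definition}
A vertex is a \emph{winner} if it is absorbed by time $R$ at a position $\ge B$, and a \emph{loser} if it is absorbed by time $R$ at a position $\le-B$. It is \emph{high} if it has a record at a level greater than $3R$. It is \emph{exceptional} if it is neither a winner nor a loser, or if $|\sum_{r=\tau}^{\tau'}e^{i\pi\Theta_r/D}|>\Lambda$ for some $0\le\tau\le\tau'<R$.
\end{definition}

The sizes of these classes do not depend on $J$. Let $h$ be the number of high vertices.

\begin{lemma}\label{lm:sizes}
{\bf (1)} Every winner is high, and there are at most $(\frac12+\frac3k)h$ winners.

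{\bf (2)} $h\ge N/4$.

{\bf (3)} There are at most $h/k$ exceptional vertices.
\end{lemma}
\begin{proof}
{\bf (1)} The first time that an unabsorbed walk exceeds $3R$, it has a record at a level at most $4R<B$. So winners are high. Condition on the history up to that time, and let $w$ be the probability of winning. The position at absorption, or at time $R$ if that comes first, is always at least $-B-R$. Optional stopping gives $4R\ge wB-(1-w)(B+R)$. Hence $w\le\frac{B+5R}{2B+R}\le\frac12+\frac3k$.

{\bf (2)} Exactly $N$ vertices are born at time $0$ and level $-1$. If a fraction $w$ of them are not losers, optional stopping gives $-1\le w(B+R)-(1-w)B$, so $w\ge1/3$. By Lemma~\ref{lm:walk}, {\bf (2)}, at most a $2\rho^R\le1/12$ fraction are unabsorbed. So at least $N/4$ are winners.

{\bf (3)} By Lemmas~\ref{lm:walk} and~\ref{lm:supply}, the number of unabsorbed vertices is at most
$$
\sum_{\tau\in[R]}BN\rho^\tau\cdot2\rho^{R-\tau}\le2BRk^{-20}N.
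$$
For fixed $\tau,\tau'$, Hoeffding's inequality for the real and imaginary parts shows that the exponential sum exceeds $\Lambda$ with probability at most $4e^{-\Lambda^2/(4R)}=4k^{-20}$. By~\eqref{eq:V} this accounts for at most $4R^2k^{-20}BLN$ vertices. The two counts add up to $O(k^{-8})N\le h/k$.
\end{proof}

\subsection{Edges}
The \emph{$\tau$-prefix} of a vertex consists of its type and $x_{<\tau}$. Together with $J_{<\tau}$, it determines $\Theta_{\tau-1}$, whether the vertex has a record at time $\tau$, and the level of that record. Exactly $F(\tau,a)|X|^\tau$ prefixes have a record at time $\tau$ and level $a$.

By Lemma~\ref{lm:supply}, for each $\tau\in[R]$ there is an injection $\psi_\tau$ that maps every prefix with a record at time $\tau$ and level $b>3R$ to a prefix with a record at time $\tau$ and level $3R-b$. We fix such an injection as a function of $J_{<\tau}$ only.

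\begin{definition}[Links]
Let $\tau\in[R]$ and $j\in[t]$. For each vertex $u=(y,x_\tau,x_{>\tau})$ whose prefix $y$ is in the domain of $\psi_\tau$, the set $E_{\tau,j}$ contains the \emph{link} $(u,v)$, where
$$
v=\big(\psi_\tau(y),\ x_\tau+a_j+\lambda(y)e_1,\ x_{>\tau}\big),\qquad\lambda(y)=\Theta_{\tau-1}(y)-\Theta_{\tau-1}(\psi_\tau(y))+D,
$$
and $e_1$ is the first unit vector of $X$. The links in $E_{\tau,J_\tau}$ are called \emph{special}.
\end{definition}

The sets $E_{\tau,j}$ depend only on $J_{<\tau}$, and within each of them the map $u\mapsto v$ is injective. No pair of vertices is linked twice. Indeed, $\tau$ is the last block in which the two vertices differ, $u$ is the one with positive position at time $\tau$, and the difference in block $\tau$ determines $j$.

The shift $\lambda(y)$ is chosen so that every link $(u,v)\in E_{\tau,j}$ satisfies
\begin{equation}\label{eq:link}
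p_\tau(u)+p_\tau(v)=3R,\qquad\Theta_r(v)=\Theta_r(u)+D+\langle a_{J_\tau},a_j\rangle\quad\text{for all }r\ge\tau.
\end{equation}

\begin{lemma}[Ordinary links are covered]\label{lm:cover}
Every link that is not special has an endpoint that is a winner or is exceptional.
\end{lemma}
\begin{proof}
Let $(u,v)\in E_{\tau,j}$ with $j\ne J_\tau$, and suppose that both endpoints are non-exceptional losers. Let $\beta=\langle a_{J_\tau},a_j\rangle$, so that $|\beta|\le\delta D$. Rounding changes each value of $g$ by less than $1$. So by~\eqref{eq:link}, for $\tau\le\tau'\le R$,
\begin{align*}
p_{\tau'}(u)+p_{\tau'}(v)&=3R+\sum_{r=\tau}^{\tau'-1}\big(g(\Theta_r(u))-g(\Theta_r(u)+\beta)\big)\\
&\ge3R-2R-R\,|1-e^{i\pi\beta/D}|\cdot\Big|\sum_{r=\tau}^{\tau'-1}e^{i\pi\Theta_r(u)/D}\Big|\ \ge\ R-R\pi\delta\Lambda=0.
\end{align*}
At the first time that one of the two vertices is absorbed, its position is at most $-B$. The other is then at a position at least $B$ and is a winner, a contradiction.
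\end{proof}

\begin{lemma}[Special links match the high losers]\label{lm:match}
There is a set of vertex-disjoint special links that joins every high loser to a loser that is not high.
\end{lemma}
\begin{proof}
Let $u$ be a high loser whose last record is at time $\tau$. Then $\tau<R$ and $p_\tau(u)>3R$, so there is a link $(u,v)\in E_{\tau,J_\tau}$. Since $\langle a_{J_\tau},a_{J_\tau}\rangle=D$, equation~\eqref{eq:link} shows that $u$ and $v$ take identical steps from time $\tau$ on.

The vertex $u$ falls to $-B$ or below without exceeding $p_\tau(u)$. The vertex $v$ starts lower, so it is absorbed at the lower barrier no later than $u$, without exceeding $p_\tau(v)<0$. Hence $v$ is a loser, it is not high, and its last record is at time $\tau$. In particular $v$ determines $\tau$, and therefore $u$.
\end{proof}

\section{Proof of the lower bound (Theorem~\ref{thm:lower})}\label{sec:lower}

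\subsection{Input distribution on graphs}
The graph $\wh G$ has vertex set $V\times\{0,1,2,3\}$, with sides $V\times\{0,3\}$ and $V\times\{1,2\}$. Choose $J\in[t]^R$ uniformly at random.

Each link $(u,v)\in E_{\tau,j}$ gives two \emph{candidate} edges, $\{(u,0),(v,1)\}$ and $\{(u,1),(v,0)\}$. Let $\wh E_{\tau,j}$ be the set of these candidates. Each candidate is included in $\wh G$ independently with probability $1-1/k$. Let $Z_{\tau,j}$ be the vector of inclusion bits of $\wh E_{\tau,j}$. We index it by all of $V\times\{0,1\}$, with each candidate using the bit of its copy of $u$, so that these vectors are independent of $J$.

In round $\tau=0,\ldots,R-1$ the stream presents the included edges of $\bigcup_j\wh E_{\tau,j}$ in lexicographic order. At the end it presents the \emph{pendant} edges $\{(w,0),(w,2)\}$ and $\{(w,1),(w,3)\}$ for all winners $w$. Note that the stream up to the end of round $\tau$ does not depend on $J_{\ge\tau}$.

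\subsection{Upper and lower bounds on matchings in $\wh G$}

\begin{lemma}\label{lm:many}
Let $10/k\le\eta\le1/2$. With probability at least $3/4$, every $(\frac12+\eta)$-approximate matching of $\wh G$ has at least $2h/k$ edges in $\bigcup_\tau\wh E_{\tau,J_\tau}$.
\end{lemma}
\begin{proof}
The pendant edges and the candidates given by Lemma~\ref{lm:match} form a matching with two edges for each absorbed high vertex. By Lemma~\ref{lm:sizes} it has between $2h(1-1/k)$ and $2h$ edges. By Markov's inequality, with probability at least $3/4$ at most $8h/k$ of them are missing from $\wh G$. In that case $\nu(\wh G)\ge2h(1-5/k)$.

By Lemma~\ref{lm:cover}, copies $0$ and $1$ of the winners and of the exceptional vertices cover all edges outside $\bigcup_\tau\wh E_{\tau,J_\tau}$. This cover has size at most $2h(\frac12+\frac4k)$. Finally, $(\frac12+\eta)(1-\frac5k)-(\frac12+\frac4k)\ge\eta-\frac9k\ge\frac1k$.
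\end{proof}

Consider a deterministic algorithm with $s$ bits of memory and output $M_{ALG}$. Let $Y_\tau=|M_{ALG}\cap\wh E_{\tau,J_\tau}|$ if all edges of this intersection are included in $\wh G$, and let $Y_\tau=0$ otherwise.

\begin{lemma}\label{lm:info}
For every $\tau\in[R]$ one has $\E[Y_\tau]\le k(s/t+1)$.
\end{lemma}
\begin{proof}
We measure information in nats. Let $\Pi$ be the memory state after round $\tau$. The output is a function of $\Pi$, $J$ and the inclusion bits of later rounds. Moreover, $J_{\ge\tau}$ is independent of $(J_{<\tau},\Pi,(Z_{\tau,j})_j)$. Therefore
$$
I(Z_{\tau,J_\tau};M_{ALG}\mid J)\le I(Z_{\tau,J_\tau};\Pi\mid J)=\frac1t\sum_{j\in[t]}I(Z_{\tau,j};\Pi\mid J_{<\tau})\le\frac st.
$$
The last step uses the independence of the vectors $Z_{\tau,j}$.

Let $\mathcal P$ be the joint law of $(J,M_{ALG},Z_{\tau,J_\tau})$, and let $\mathcal Q$ be the law obtained by resampling the last component. The leftmost quantity above is $\mathrm{KL}(\mathcal P\|\mathcal Q)$. Under $\mathcal Q$, condition on $J$ and $M_{ALG}$, and let $y=|M_{ALG}\cap\wh E_{\tau,J_\tau}|$. The conditional expectation of $e^{Y_\tau/k}$ is then at most $1+(1-1/k)^ye^{y/k}\le2$. The Donsker-Varadhan inequality $\E_{\mathcal P}[f]\le\mathrm{KL}(\mathcal P\|\mathcal Q)+\ln\E_{\mathcal Q}[e^f]$, applied to $f=Y_\tau/k$, gives the lemma.
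\end{proof}

\subsection{Proof of Theorem~\ref{thm:lower}}
Let $k$ be the larger of $\lceil10/\eta\rceil$ and a sufficiently large absolute constant. Then $k=O(1/\eta)$ and $k\le\ln n$. We have $R=O(k^2\ln k)$ and $D=O(k^2\ln^2k\ln t)$. So for $c=1$ and $t\le n$, equation~\eqref{eq:V} gives
$$
\ln(4|V|)=O(RD\ln D)\le C_1k^4\ln^3k\cdot\ln t\cdot\ln\ln n
$$
for an absolute constant $C_1\ge1$. Set
$$
t=\left\lfloor\exp\left(\frac{\ln n}{C_1k^4\ln^3k\,\ln\ln n}\right)\right\rfloor.
$$
If $C$ is large enough, the assumption on $\eta$ implies $t\ge(\ln n)^{24}\ge k^{24}$. Since $4|V|\le n$ for $c=1$, we can choose $c$ so that $n/2\le4|V|\le n$. We add isolated vertices to reach exactly $n$.

Take an algorithm as in the theorem that uses $s$ bits. By Lemma~\ref{lm:many}, with probability at least $1/4$ it outputs a matching of $\wh G$ with at least $2h/k$ edges in $\bigcup_\tau\wh E_{\tau,J_\tau}$. Fix its random bits so that this remains true. Lemma~\ref{lm:info} then gives
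$$
\frac h{2k}\le\sum_{\tau\in[R]}\E[Y_\tau]\le Rk\Big(\frac st+1\Big).
$$
By Lemma~\ref{lm:sizes} and~\eqref{eq:V} we have $h\ge|V|/(4BL)\ge n/(32BL)$. Hence
$$
\frac st+1\ge\frac n{64k^3R^2L}\ge\frac{2n}{k^{12}}.
$$
It follows that $s\ge nt/k^{12}\ge n\sqrt t$, which is the claimed bound. \qed

\section{The algorithm}\label{sec:alg}

\subsection{Notation and parameter setting}
From now on $G=(V,E)$ is an arbitrary simple graph on $n$ vertices. Set
$$
\kappa=\big\lceil\sqrt{\ln(2n)}\,\big\rceil,\qquad K=3000\kappa,\qquad\sigma=144\kappa^2.
$$
The algorithm stores a subgraph $H$, as a list of edges in order of arrival. It never deletes an edge, and at the end it outputs a maximum matching of $H$. Let $d(v)$ be the current degree of $v$ in $H$, and let $|H|$ be the number of stored edges.

Let $\Omega=V\times\{\pm1\}$ be the set of \emph{labels}. For a nonnegative measure $\mu$ on $\Omega$, let $|\mu|$ be its total mass, and let $\mu^*(z,\epsilon)=\mu(z,-\epsilon)$. Each vertex $v$ has a measure $\mu_v$, initially zero, and we maintain the invariant
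\begin{equation}\label{eq:mass}
|\mu_v|=d(v)(K-d(v)).
\end{equation}
If $|\mu_v|>0$, let $\pi_v=\mu_v/|\mu_v|$. We say that $u$ \emph{sends} an amount $a$ to $v$ when $a\pi_u$ is subtracted from $\mu_u$ and $a\pi_u^*$ is added to $\mu_v$. The measures are functions of the stored list and are not kept in memory.

\subsection{Processing an edge}
When an edge $uv$ arrives, apply the first rule that fits.
\begin{enumerate}
\item If $d(u)+d(v)>K$ or $\max\{d(u),d(v)\}=K$, discard the edge.
\item If $d(u)+d(v)\le K-2$, store it. We call it \emph{light}.
\item If $\min\{d(u),d(v)\}<K/20$, store it. We call it \emph{lopsided}.
\item Compute the total variation distance between $\pi_u$ and $\pi_v^*$ to within $1/12$. If the estimate is at least $5/12$, store the edge and call it \emph{mixing}. Otherwise discard it.
\end{enumerate}
In rule 4 the true distance is at least $1/3$ if the edge is stored, and at most $1/2$ if it is discarded. Both degrees then lie in $[K/20,19K/20]$, so
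\begin{equation}\label{eq:heavy}
|\mu_u|,|\mu_v|\ge K^2/25\ge2\sigma.
\end{equation}

When $uv$ is stored, the measures are updated in three steps.
\begin{description}
\item[(a)] If the edge is mixing, $u$ and $v$ simultaneously send $\sigma$ to each other.
\item[(b)] The masses required by~\eqref{eq:mass} change by $K-1-2d(u)$ and $K-1-2d(v)$, in terms of the old degrees. If these changes have opposite signs, the endpoint with the negative change sends the smaller of their absolute values to the other endpoint.
\item[(c)] If an endpoint $w$ still has too little mass, the missing amount is \emph{created} on the label $(w,+1)$. If it has too much, the surplus is \emph{destroyed} by scaling $\mu_w$ down.
\end{description}
The two changes in {\bf (b)} add up to $2(K-1-d(u)-d(v))$. Thus a light edge creates at least $2$ units and destroys none, while any other stored edge creates none and destroys at most $2$. During one update at most $2\sigma+K$ units cross the edge, and at most $\sigma+K$ units are removed from either endpoint.

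\begin{lemma}\label{lm:space}
The algorithm can be implemented in polynomial time with $O(n\log^{3/2}n)$ bits.
\end{lemma}
\begin{proof}
All degrees are at most $K$, so $|H|=O(n\sqrt{\log n})$. A maximum matching of $H$ can be found in polynomial time with $O(n+|H|)$ words of memory.

To carry out rule 4, go over $z\in V$ one at a time. For each $z$ replay the stored list, keeping only the degrees and the $2n$ numbers $\mu_w(z,\pm1)$, $w\in V$. Then add the contribution of the labels $(z,\pm1)$ to the distance. By~\eqref{eq:mass}, each update is an affine map of these numbers whose coefficients are determined by the degrees. Its linear part does not increase the $\ell_1$ norm. Rounding errors therefore accumulate additively, and $O(\log n)$ bits per number suffice.
\end{proof}

\section{Analysis of the algorithm (Theorem~\ref{thm:alg})}\label{sec:analysis}
Unless stated otherwise, $H$, degrees and measures now refer to the end of the stream. Let $Q=\sum_vd(v)(K-d(v))$ be the total mass. We show that $Q$ is large, and then that $Q$ is a lower bound for a multiple of $2\nu(H)-\nu(G)$.

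\subsection{Lower bound on the total mass}

\begin{lemma}\label{lm:Q}
$Q\ge|H|$.
\end{lemma}
\begin{proof}
Let $Q^+$ be the total mass ever created. Let $h_1,h_2,h_3$ be the numbers of light, lopsided and mixing edges. We have
$$
h_1\le Q^+/2\qquad\text{and}\qquad Q\ge Q^+-2h_2-2h_3.
$$

When a lopsided edge arrives, its endpoint of larger degree has degree in $[19K/20,K)$. A vertex $v$ that ever plays this role does so at most $K/20\le d(v)/19$ times. Hence $h_2\le2|H|/19$.

To bound $h_3$, let $\Ent(\mu)$ be $|\mu|$ times the Shannon entropy of $\mu/|\mu|$ in nats, with $\Ent(0)=0$. This function is homogeneous and concave, hence superadditive, and $\Ent(\mu^*)=\Ent(\mu)$. Consider the potential $\Phi=\sum_v\Ent(\mu_v)$. Sending or creating mass does not decrease $\Phi$. Destroying an amount $a$ decreases it by at most $a\ln(2n)$.

Now consider step {\bf (a)} for a mixing edge $uv$. Let $p=\pi_u$, $q=\pi_v^*$ and $r=(p+q)/2$. After the step,
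$$
\mu_u=(|\mu_u|-2\sigma)p+2\sigma r\qquad\text{and}\qquad\mu_v^*=(|\mu_v|-2\sigma)q+2\sigma r.
$$
By~\eqref{eq:heavy}, superadditivity and Pinsker's inequality, $\Phi$ increases by at least
$$
2\sigma\big(2\Ent(r)-\Ent(p)-\Ent(q)\big)=2\sigma\big(\mathrm{KL}(p\|r)+\mathrm{KL}(q\|r)\big)\ge2\sigma\|p-q\|_{TV}^2\ge\frac{2\sigma}9\ge32\ln(2n).
$$
At the end $\Phi\le Q\ln(2n)$, and the total mass destroyed is $Q^+-Q$. Therefore $h_3\le Q^+/32$.

Adding the three bounds gives $|H|\le\frac{17}{32}Q^++\frac2{19}|H|$, that is, $Q^+\ge\frac{32}{19}|H|$. Hence
$$
Q\ge\tfrac{15}{16}Q^+-\tfrac4{19}|H|\ge\tfrac{26}{19}|H|.\qedhere
$$
\end{proof}

\subsection{Upper bound on matchings in $G$}
We use the Tutte-Berge formula in the following standard form (see~\cite{LP}). There is a set $C\subseteq V$ such that every component $U$ of $H-C$ has odd size and
$$
\nu(H)=|C|+\sum_U\frac{|U|-1}2.
$$
Let $I$ be the set of isolated vertices of $H-C$. The remaining components have at least three vertices each; we call them \emph{large}, and let $O$ be their union. For a vertex $v$ of a large component $U$, let $d_U(v)$ be its degree in $H[U]$, and let $f(v)=K-d_U(v)$.

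\begin{claim}\label{cl:three}
Every large component $U$ has three vertices with $f(v)\ge2K/5$.
\end{claim}
\begin{proof}
Let $A=\{v\in U:d_U(v)\le K/2+3\}$. It suffices to show that $|A|\ge3$. If $|A|\le2$, then $U\setminus A$ is nonempty and spans an edge of $H$. Let $xy$ be the last such edge to be stored. As $H$ is simple, from the arrival of $xy$ onward each of $x$ and $y$ gains at most three neighbors in $U$. So both had degree greater than $K/2$ when $xy$ arrived, contradicting rule 1.
\end{proof}

Fix a maximum matching $M_{OPT}$ of $G$. Let $M$ be the set of its edges that were discarded and have no endpoint in $C$. For $e=uv\in M$ let $x_e=d(u)+d(v)-K$. Since $e$ was discarded, $x_e\ge-1$. Call an edge of $H$ \emph{bad} if it joins $C$ to $C\cup O$, and let $X$ be the number of bad edges. Finally, let
$$
Y=\sum_{v\in C\cup O}(K-d(v)),\qquad Z=\sum_{v\in I\setminus V(M)}d(v),\qquad\Gamma=K\,(2\nu(H)-\nu(G)).
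$$

\begin{lemma}\label{lm:gamma}
$\Gamma\ge\frac16(X+Y)+Z+\sum_{e\in M}x_e$.
\end{lemma}
\begin{proof}
A stored edge of $M_{OPT}$ that avoids $C$ lies inside a large component $U$. Let $j_U$ be the number of such edges in $U$, and let $U'$ be the set of the other $|U|-2j_U$ vertices of $U$. Then $\nu(G)\le|C|+|M|+\sum_Uj_U$, where sums over $U$ range over the large components. So
\begin{equation}\label{eq:gamma}
\Gamma\ge K|C|+\sum_UK(|U|-1-j_U)-K|M|.
\end{equation}
Writing $e_H(\cdot)$ for numbers of edges of $H$, we have
\begin{align*}
K|C|&=\sum_{v\in C}(K-d(v))+2e_H(C)+e_H(C,V\setminus C),\\
K(|U|-1-j_U)&=\sum_{v\in U'}d_U(v)+b_U,\qquad\text{where }b_U=\sum_{v\in U'}f(v)+K(j_U-1).
\end{align*}
All endpoints of $M$ lie in $I\cup\bigcup_UU'$. Hence
$$
e_H(C,V\setminus C)+\sum_U\sum_{v\in U'}d_U(v)\ge Z+\sum_{uv\in M}(d(u)+d(v)).
$$

Let $f_U=\sum_{v\in U}f(v)$. We claim that $b_U\ge f_U/6$.
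\begin{itemize}
\item If $j_U=0$, then $b_U=f_U-K$, and $f_U\ge6K/5$ by Claim~\ref{cl:three}.
\item If $j_U=1$, then $b_U\ge2K/5$ by Claim~\ref{cl:three}, and $f_U\le b_U+2K\le6b_U$.
\item If $j_U\ge2$, then $f_U\le\sum_{v\in U'}f(v)+2j_UK\le4b_U$.
\end{itemize}
Finally, $\sum_Uf_U=\sum_{v\in O}(K-d(v))+e_H(C,O)$ and $X=e_H(C)+e_H(C,O)$. Substituting these relations into~\eqref{eq:gamma} gives the lemma.
\end{proof}

\subsection{Key lemma: few edges remain open}
Call $e\in M$ \emph{open} if $x_e\le0$ and neither endpoint has degree $K$. Call it \emph{closed} otherwise. Closed edges have $x_e\ge0$, so only open edges can contribute negatively in Lemma~\ref{lm:gamma}. Let $m$ be the number of open edges.

\begin{lemma}\label{lm:open}
$m\le(X+Y)/24$.
\end{lemma}
\begin{proof}
Degrees never decrease, so every open edge was discarded by rule 4. Its endpoints therefore have final degrees at least $K/20$, and hence at most $19K/20$. An open edge with an endpoint in $O$ thus contributes at least $K/20\ge24$ to $Y$. Since $M$ is a matching, there are at most $Y/24$ such edges. It remains to count the open edges with both endpoints in $I$.

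Let $\chi$ equal $1$ on $C$, $-1$ on $I$ and $0$ on $O$. Mass with label $(z,\epsilon)$ held by a vertex $v$ is \emph{consistent} if $\epsilon\chi(z)=\chi(v)$, and \emph{inconsistent} otherwise. All mass is consistent when it is created. A stored edge $uv$ that is not bad has $\chi(v)=-\chi(u)$, and sending flips $\epsilon$. So consistent mass stays consistent when it is sent along such an edge. The total inconsistent mass at the end is therefore at most
\begin{equation}\label{eq:incons}
(2\sigma+K)X.
\end{equation}

Let $uv$ be open with $u,v\in I$, and consider the moment it arrived. Let $\alpha_u$ and $\alpha_v$ be the fractions of inconsistent mass at $u$ and $v$ at that time. For $\Omega_-=\{(z,\epsilon):\epsilon\chi(z)=-1\}$ we have
$$
\pi_u(\Omega_-)=1-\alpha_u\qquad\text{and}\qquad\pi_v^*(\Omega_-)\le\alpha_v.
$$
Since rule 4 discarded the edge, $1-\alpha_u-\alpha_v\le1/2$. By~\eqref{eq:heavy}, $u$ and $v$ together held at least $K^2/50$ inconsistent mass.

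The sum $d(u)+d(v)$ was at least $K-1$ at that moment, and it is at most $K$ at the end. So at most one later stored edge touches $u$ or $v$, and that edge touches only one of them. At the end, the inconsistent mass at $u$ and $v$ is therefore still at least
$$
K^2/50-\sigma-K\ge24(2\sigma+K).
$$
By~\eqref{eq:incons}, the matching $M$ contains at most $X/24$ such edges.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}
By Lemma~\ref{lm:open}, the open edges contribute at least $-m\ge m-(X+Y)/12$ to $\sum_ex_e$. So Lemma~\ref{lm:gamma} gives
\begin{equation}\label{eq:final}
\Gamma\ge\frac Y{12}+Z+\sum_{e\text{ closed}}x_e+m,
\end{equation}
and every term on the right is nonnegative. We compare these terms with the total mass.
\begin{itemize}
\item The vertices of $C\cup O$ hold at most $KY$, and those of $I\setminus V(M)$ hold at most $KZ$.
\item The endpoints of any edge hold at most $K^2/2$ together. We use this for open edges and for closed edges with $x_e\ge1$.
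\item A closed edge with $x_e=0$ has endpoints of degrees $K$ and $0$, which hold no mass.
\end{itemize}
As $K\ge24$, it follows from~\eqref{eq:final} that $Q\le K^2\Gamma/2$, and also that $Y\le12\Gamma$. Using Lemma~\ref{lm:Q},
$$
K\nu(H)\le K|C\cup O|=\sum_{v\in C\cup O}d(v)+Y\le2|H|+Y\le2Q+Y\le2K^2\Gamma.
$$
By the definition of $\Gamma$, this says that $\nu(G)\le(2-\frac1{2K^2})\nu(H)$. Therefore
$$
\nu(H)\ge\Big(\frac12+\frac1{8K^2}\Big)\nu(G).
$$
Since $K^2=O(\log n)$, this and Lemma~\ref{lm:space} prove the theorem. \qed

\end{document}
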